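\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{teor}{Theorem}[section]
\newtheorem{lemma}[teor]{Lemma}
\newtheorem{propos}[teor]{Proposition}
\newtheorem{corol}[teor]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[teor]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\numberwithin{equation}{section}
\begin{document}
\title{Convergent orbits at non-resonant elliptic fixed points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We construct a germ of biholomorphism of $(\C^2,0)$ whose eigenvalues have modulus one and satisfy no multiplicative relation, and which has a non trivial orbit converging to the origin. In dimension one this is impossible, by P\'erez-Marco's solution of a problem of Dulac and Fatou. The germ is formally linearizable, so no index or other formal invariant detects the orbit. In dimension four we obtain a parabolic curve at such a point.
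\end{abstract}
\maketitle

\section{Introduction}
Let $f$ be a germ of biholomorphism of $(\C^d,0)$ whose eigenvalues have modulus one. A basic problem is to decide whether $f$ has a \emph{convergent orbit}, that is, a point $p\neq0$ with $f^n(p)\to0$. Such orbits are usually found on parabolic curves. A \emph{parabolic curve} is an injective holomorphic map $\varphi:\Delta\to\C^d$, where $\Delta\subset\C$ is a simply connected domain with $0\in\partial\Delta$, such that $\varphi(\zeta)\to0$ as $\zeta\to0$, the set $\varphi(\Delta)$ is forward invariant, and $f^n\to0$ on it.

The known answers go in two directions. The first gives existence. Hakim \cite{HA} treated generic germs tangent to the identity, and Abate \cite{AB} all those in $\C^2$ with an isolated fixed point. Near a curve of fixed points Abate, Bracci \cite{BR} and Degli Innocenti \cite{DI} obtained parabolic curves from a condition on the Camacho--Sad index \cite{CS} and its extension to singular curves. There are also results for other resonant germs \cite{BZ} and along formal invariant curves \cite{LRSV}; see \cite{LH} for a recent survey. In every case the orbits come from a multiplicative relation among the eigenvalues, and they are detected by the formal type of $f$.

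The second direction gives non existence. In dimension one P\'erez-Marco \cite{PM1} proved that there is no convergent orbit when the multiplier is not a root of unity, whether or not $f$ is linearizable. His theorem was extended in \cite{LRT} to germs with a single neutral eigenvalue, away from the strong stable manifold. With several neutral eigenvalues the same conclusion holds under Brjuno's condition, because $f$ is then linearizable.

This leaves the question whether a resonance is necessary for a convergent orbit, as it is in dimension one. As far as I know the question was open in every dimension $d\geq2$. The answer is negative already in the plane.

\begin{teor}\label{teor:main}
There are a germ of biholomorphism $f$ of $(\C^2,0)$ with eigenvalues $e^{2\pi i\alpha},e^{2\pi i\beta}$, where $1,\alpha,\beta$ are real and linearly independent over $\Q$, and a point $p\neq0$ such that $f^n(p)\to0$.

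Moreover $(\alpha,\beta)$ can be chosen in any non empty open set, and $f$ can be chosen holomorphic on the unit bidisc and arbitrarily close to its linear part. The coordinate axes are invariant, and the directions of the points $f^n(p)$ accumulate on both of them.
\end{teor}

With more variables a simpler construction gives a whole parabolic curve, lying in a leaf of a foliation.

\begin{teor}\label{teor:flow}
There is a holomorphic vector field on $\C^4$, singular at $0$ with eigenvalues $i\omega_1,\dots,i\omega_4$, where $2\pi,\omega_1,\dots,\omega_4$ are real and linearly independent over $\Q$, which has a non constant real trajectory converging to $0$. Its time-one map has a parabolic curve.
\end{teor}

I do not know whether the dimension in Theorem~\ref{teor:flow} is optimal, nor exactly which frequencies can occur.

Both examples are limits of resonant systems, in the spirit of Anosov and Katok \cite{AK}. Frequencies whose good rational approximations alternate appear in Yoccoz \cite{YO}. Fayad, Marco and Sauzin \cite{FMS} used successive resonances to attract an orbit to an elliptic point of a Gevrey symplectic map. I also recall an announcement of real analytic Hamiltonian examples by Fayad, Paradela, Saprykina and Seara. Symplectic eigenvalues come in pairs $\lambda,1/\lambda$, so they are resonant in the present sense. Controlling a parabolic implosion by a second parabolic variable is an idea of \cite{ABDPR}.

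\section{Preliminary results}
We use the maximum norm on $\C^2$. A map is \emph{special} if it has the form
\[
(x,y)\mapsto(\lambda xe^{a},\mu ye^{b}),\qquad \lambda\mu\neq0,\quad a\in(x),\quad b\in(y).
\]
Special germs preserve the axes and form a group. All our changes of coordinates in $\C^2$ are special. Let $\mathcal C$ be the set of special maps with $|\lambda|=|\mu|=1$, holomorphic near the closed unit bidisc, with $\|Df-Df(0)\|<1/2$ on it. They are injective there. Distances in $\mathcal C$ are $C^1$ distances on the closed bidisc.

Let $P$ be a one-dimensional germ whose multiplier is a primitive $N$-th root of unity. If $P^N\neq\mathrm{id}$ then $P^N(x)=x+ax^{jN+1}+\cdots$ with $a\neq0$, $j\geq1$, and we call $P$ \emph{parabolic of order} $jN$. The numbers $j$ and $a$ are invariant under conjugacies tangent to the identity.

For $d=2,3$ put $\theta_d=\sum_{k\geq1}d^{-10^k}$. A number $\alpha=r\pm d^{-m}\theta_d$, with $r\in\Z[1/d]$ and $m\geq0$, is called \emph{$d$-admissible}. Comparing $\theta_d$ with its first partial sum of denominator larger than $k$ gives
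\begin{equation}\label{eq:dioph}
\operatorname{dist}(k\theta_d,\Z)\geq \mathrm{const}\cdot k^{-10},\qquad k\geq1.
\end{equation}
So admissible numbers are Diophantine. The partial sums also give infinitely many reduced fractions $l/N$ with
\begin{equation}\label{eq:approx}
N\text{ a power of }d,\qquad |\alpha-l/N|\leq N^{-9}.
\end{equation}

We need two classical facts on Siegel discs. The second is Siegel's theorem with the polynomial bounds given by Newton's method.

\begin{teor}[\cite{HE}, \cite{PM2}]\label{teor:herman}
Let $P$ be univalent near a closed disc $\overline U$ centered at $0$, with $P(0)=0$ and Diophantine rotation number. The largest domain in $U$, containing $0$, on which $P$ is conjugate to a rotation is not relatively compact in $U$.
\end{teor}

\begin{teor}[see {\cite[II.6]{CG}}]\label{teor:siegel}
There is $K$ with the following property. Let $0<\delta<1/2$, $|\mu|=1$ and $|\mu^k-1|\geq\delta k^{-10}$ for $k\geq1$. If $P(Y)=\mu Y+O(Y^2)$ is holomorphic and $|P(Y)-\mu Y|\leq\delta^K$ on the unit disc, then $P$ is linearized by a univalent map on $\{|Y|<1-\delta\}$ which moves points by at most $\delta$.
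\end{teor}

We also use two normal forms. The first holds along a Siegel disc.

\begin{lemma}\label{lemma:disc}
Let $g=(\lambda Xe^a,\mu Ye^b)$ be holomorphic on the unit bidisc, with $a\in(X)$, $b\in(XY)$ and $|a|,|b|\leq1$. Suppose that $\lambda$ has order $N$, that $|\mu|=1$, and that $|\lambda^j\mu^k-1|\geq\delta k^{-10}$ for $j\geq0$, $k\geq1$, where $0<\delta<1/2$. For every $M$ there are $K=K(M,N)$ and a special change of coordinates $(Xe^{h_1},Ye^{h_2})$ on $\{|X|<\delta^{2K},\,|Y|<1-\delta\}$, with $|h_i|\leq\delta^{-K}|X|$, after which
\[
g=\big(\lambda Xe^{A(X^N)+R_1},\ \mu Ye^{R_2}\big),\qquad |R_i|\leq\delta^{-K}|X|^M.
\]
Here $A$ is a polynomial with $A(0)=0$ and coefficients at most $\delta^{-K}$.
\end{lemma}
\begin{proof}
We treat in turn the terms $a_j(Y)X^j$ and $b_j(Y)X^j$ of $a$ and $b$, for $1\leq j<M$. Conjugation by $(Xe^{X^j\phi(Y)},Ye^{X^j\psi(Y)})$ adds $\phi(Y)-\lambda^j\phi(\mu Y)$ to $a_j$, does the same with $\psi$ to $b_j$, and leaves lower orders unchanged. Since $b_j(0)=0$, we can remove everything except $a_j(0)$ when $N$ divides $j$. If each step gives up $\delta/M$ of the radius in $Y$, the small divisor bound and Cauchy's estimates bound all new terms by a power of $1/\delta$ depending only on $M$ and $N$.
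\end{proof}

The second is uniform in a large denominator. Let $\|\cdot\|$ be the sum of the moduli of the Taylor coefficients.

\begin{lemma}\label{lemma:rational}
Fix $q$, $M$ and $r<1$. Let $g=(\lambda Xe^a,\mu Ye^b)$ be special, where $\lambda,\mu$ have coprime orders $N,q$, and $\|a\|,\|b\|=O(N^{-3})$. For large $N$ there is a special change of coordinates $H=(Xe^{h_1},Ye^{h_2})$, with $\|h_i\|=O(N^{-2})$, after which
\[
g=\big(\lambda Xe^{A+R_1},\ \mu Ye^{B+R_2}\big).
\]
Here $A\in(X^N)$ and $B\in(Y^q)$ are polynomials in $X^N,Y^q$, of degree less than $3N$ in $X$ and of norm $O(N^{-3})$. On the bidisc of radius $r$ we have $R_i=O(|X|^{3N}+|Y|^M)$, uniformly in $N$.
\end{lemma}
\begin{proof}
We work modulo the ideal $I=(X^{3N},Y^M)$. Let $\Lambda$ be the linear part of $g$, and put $h=(h_1,h_2)$ and $G=(\lambda Xe^A,\mu Ye^B)$. The equation $g\circ H=H\circ G$ reads
\[
h\circ\Lambda-h+(A,B)=(a,b)\circ H-(h\circ G-h\circ\Lambda).
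\]
We look for $h$ without monomials in $X^N,Y^q$. The other monomials have divisors at least $1/(Nq)$. So the linear operator on the left has a bounded inverse for the norm $\|h\|/N+\|(A,B)\|$.

Composition with $H$ multiplies $X^iY^k$ by $e^{ih_1+kh_2}$, where $i+k=O(N)$, and similarly for $G$. Hence on a ball of radius $O(N^{-3})$ the right side has size $O(N^{-3})$ and Lipschitz constant $O(1/N)$. It preserves divisibility of the two components by $X$ and by $Y$. The contraction principle gives the solution.

The derivatives of $h$ are $O(1/N)$. So the $R_i$ are holomorphic and bounded on a bidisc of radius $1-O(N^{-2})$. They belong to $I$, and Cauchy's estimates conclude.
\end{proof}

\section{Proof of the result}
We approximate $f$ by maps for which one coordinate of the orbit tends to zero, while the other rotates in a Siegel disc. The two coordinates exchange their roles at each step.

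\begin{defin}
Let $f\in\mathcal C$, and let $f^n(p)=(x_n,y_n)$ satisfy $\sup_n|f^n(p)|<1$. The pair $(f,p)$ is \textbf{of type $Y$} if:
\begin{enumerate}
\item $\lambda=e^{2\pi i\alpha}$, with $\alpha$ $2$-admissible;
\item the order $q$ of $\mu$ is a power of $3$, and the restriction of $f$ to the $y$-axis is parabolic of order $q$;
\item $0\neq y_n\to0$;
\item the restriction of $f$ to the $x$-axis has a linearizing map $h$, univalent near a disc $\{|X|\leq r_0\}$, $r_0>0$, with values in the unit disc, and $|h^{-1}(x_n)|\to r_0$.
\end{enumerate}
Type $X$ is defined by exchanging $x$ with $y$, and $2$ with $3$. We put $m(f,p)=\limsup_n|f^n(p)|$.
\end{defin}

In type $Y$ the points $x_n$ accumulate on the whole curve $h(\{|X|=r_0\})$. Hence $m(f,p)=\max_{|X|\leq r_0}|h(X)|$.

\begin{propos}\label{propos:step}
Let $(f,p)$ be of one of the two types and let $\varepsilon>0$. There is a pair $(f',p')$ of the other type, $\varepsilon$-close to $(f,p)$, such that $m(f',p')<\varepsilon$ and
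\begin{equation}\label{eq:control}
|f'^n(p')|\leq\max\{|f^n(p)|,\,m(f,p)\}+\varepsilon\qquad\text{for all }n\geq0.
\end{equation}
\end{propos}

By symmetry we assume that $(f,p)$ is of type $Y$. The proof has two steps.
\begin{enumerate}
\item We make $\alpha$ rational, so that $x_n$ also tends to zero, but slowly.
\item We make the second frequency irrational. On the axis, $y_n$ would then leave again, by parabolic implosion. The slow variable $x_n$ pushes it into the new Siegel disc before this happens.
\end{enumerate}

\subsection{A degenerate parabolic point on the axis}
Let $P$ be the restriction of $f$ to the $x$-axis. Choose $R>1$ such that $f$ is holomorphic and injective near the closed bidisc of radius $R$. By Theorem~\ref{teor:herman}, the Siegel disc of $P$ in $\{|x|<R\}$ contains a point of modulus larger than $1$. After multiplying $X$ by a constant, $h$ is univalent on $\{|X|<r'\}$, with
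\[
r_0<1<r',\qquad |h(1)|>1.
\]
Let $N\to\infty$ along \eqref{eq:approx}, and put $\lambda_N=e^{2\pi il/N}$.

\begin{lemma}\label{lemma:pole}
Let $\gamma>0$. There are maps $P_N(x)=\lambda_Nx+O(x^2)$ such that, on every compact subset of $\{|x|<R\}\setminus\{h(1)\}$ and for large $N$, $P_N$ is holomorphic and $P_N-P=O(N^{-9})$. Moreover, in the coordinate $X=h^{-1}(x)$,
\[
P_N^N(X)=X+a_NX^{2N+1}+\cdots,\qquad|a_N|\geq e^{-\gamma N}.
\]
\end{lemma}
\begin{proof}
Fix $r_2\in(1,r')$. Decreasing $\gamma$, assume $e^\gamma<r_2$, and fix $r_1\in(e^{-\gamma/2},1)$. In the coordinate $X$, the first $N$ iterates of $P_0=(\lambda_N/\lambda)P$ are within $O(N^{-8})$ of rotations, on a disc larger than $\{|X|\leq r_2\}$. Also $P_0^N=X+O(X^{N+1})$. So $\frac1N\sum_{k<N}\lambda_N^{-k}P_0^k$ is close to the identity and conjugates $P_0$ to a map $Q_0=\lambda_NX+O(X^{N+1})$. Let $h_N$ be the resulting parametrization, so that $h_N\to h$ and $P_0\circ h_N=h_N\circ Q_0$. By the Schwarz lemma,
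\begin{equation}\label{eq:schwarz}
Q_0^k(X)=\lambda_N^kX+O\big(N^{-8}|X/r_2|^{N+1}\big),\qquad k\leq N,\ |X|\leq r_2.
\end{equation}

Put $\xi_1=1$, $\xi_2=e^{i\pi/N}$ and $\phi_j(x)=\kappa_jx^2/(x-h_N(\xi_j))$. We choose the bounded constants $\kappa_j$ so that
\[
V_j(X):=\frac{\phi_j(h_N(X))}{h_N'(X)}=\frac{X}{1-X/\xi_j}+X\psi_j(X),
\]
with $\psi_j$ holomorphic and uniformly bounded on $\{|X|\leq r_2\}$. Let $P_\tau=P_0\circ(\mathrm{id}+\tau_1\phi_1+\tau_2\phi_2)$ and $Q_\tau=h_N^{-1}\circ P_\tau\circ h_N$. For $|\tau|\leq N^{-2}$ the iterate $Q_\tau^N$ is defined and bounded on $\{|X|\leq r_1\}$. Let $B_i(\tau)$ be its coefficient of $X^{iN+1}$, for $i=1,2$.

The derivative of $Q_\tau^N$ with respect to $\tau_j$ at $\tau=0$ is
\[
(Q_0^N)'\sum_{k<N}\frac{V_j\circ Q_0^k}{(Q_0^k)'}.
\]
By \eqref{eq:schwarz}, on $\{|X|\leq r_1\}$ it equals $\sum_{k<N}\lambda_N^{-k}V_j(\lambda_N^kX)+O((r_1/r_2)^N)$. Cauchy's estimates in $X$ and in $\tau$ give
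\[
B_i(\tau)=N\big(\tau_1+(-1)^i\tau_2\big)+O\big(r_2^{-N}+N|\tau|(r_1r_2)^{-N}+N^4|\tau|^2r_1^{-2N}\big).
\]
Take $\tau=e^{-\gamma N}(1+\sigma,1-\sigma)$ with $|\sigma|\leq1$. The error is $o(e^{-\gamma N})$. By Rouch\'e's theorem $B_1=0$ for some $\sigma$, while $B_2=(2N+o(1))e^{-\gamma N}$. We let $P_N$ be the corresponding $P_\tau$.
\end{proof}

\subsection{Transition to a double parabolic point}
Let $g$ be special, with multipliers of coprime orders $N,q$, and let its restrictions to the axes be parabolic of orders $2N$ and $q$. We normalize $g$ degree by degree, by the Poincar\'e--Dulac method. Up to any given order, it becomes the composition of its linear part with the time-one map of a vector field commuting with it. After a scaling, this field gives for $u=X^N$ and $v=Y^q$ the equations
\begin{equation}\label{eq:double}
\dot u=-\tfrac12u^3+O(|u|^4+|u|^2|v|),\qquad \dot v=-v^2\big(1+Du+O(|u|^2+|v|)\big).
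\end{equation}
The scaling determines $u$, and hence the constant $D$, up to sign.

\begin{propos}\label{propos:double}
There are such a map $g\in\mathcal C$, with $D\neq0$, and two points $p_\pm$, with the following properties. The pairs $(g,p_\pm)$ are $\varepsilon$-close to $(f,p)$ and satisfy \eqref{eq:control}. Their orbits converge to $0$, and in the coordinates of \eqref{eq:double}
\[
nv_n\to1,\qquad\sqrt n\,u_n\to\pm1.
\]
\end{propos}
\begin{proof}
Choose $r_0<r<r_1<1$ and $\gamma>0$ with $re^\gamma<r_1^3$. For large $N$ put
\[
g=\big(f_1+P_N(x)-P(x),\ f_2+\epsilon_Nx^Ny^{q+1}\big),\qquad|\epsilon_N|\leq N^{-9}R^{-N}.
\]
Then $g\in\mathcal C$ and $g\to f$. The last term is resonant. It changes $D$ by a nonzero multiple of $\epsilon_N$ and does not affect the axes, so we can arrange $D\neq0$.

Apply Lemma~\ref{lemma:disc} to $f$, with the variables exchanged and $M=10q$, and scale $Y$. We get coordinates near $\{|X|\leq r_1\}\times\{0\}$, independent of $N$, in which
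\[
g=(\lambda_NXe^a,\mu Ye^b),\quad a=O(|v|^{10}+N^{-9}),\quad b=-v/q+O(|v|^2+N^{-9}).
\]
Here $v=Y^q$, and we put $w=1/v$. The same formulas hold for $f$, without the terms $N^{-9}$. In particular the $f$-orbit of $p$ has $w_n/n\to1$.

\emph{Times up to $n_1=N^4$.} Fix a large $n_0$, and let $(X_{n_0},Y_{n_0})$ be the coordinates of $f^{n_0}(p)$. Start $g$ at time $n_0$ from a point $(X,Y_{n_0})$ with $|X|\leq r$. Then $w_{n+1}=w_n+1+O(|w_n|^{-1}+N^{-9}|w_n|)$. So $|w_n-n|\leq n/10$ up to time $n_1$. During this time $\lambda_N^{n_0-n}X_n$ changes by $O(n_0^{-9}+N^{-5})$.

Now apply Lemma~\ref{lemma:rational}, with $M=10q$, on the bidisc $\{|X|\leq r_1,\ |v|\leq N^{-3}\}$ rescaled to radius one. We use the new coordinates from time $n_1$ on. They differ from the old ones by factors $1+O(N^{-2})$. By Cauchy's estimate, the map sending $X$ to $\lambda_N^{n_0-n_1}X_{n_1}$ has derivative close to $1$ near $X_{n_0}$. So a fixed, arbitrarily small disc around $X_{n_0}$ has an image containing a disc of radius independent of $N$. Hence for large $N$ we can start in this small disc and give $u_{n_1}=X_{n_1}^N$ any argument we like. We choose
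\[
T:=-\frac1{2a_Nu_{n_1}^2}>0,
\]
which allows two opposite arguments. Pulling the starting points back by $g^{n_0}$ gives $p_\pm$, as close to $p$ as we wish.

\emph{Times after $n_1$.} Put $U=|u|/r_1^N$. The leading coefficients on the axes are invariants. So Lemmas~\ref{lemma:rational} and \ref{lemma:pole} give
\begin{align*}
\log(u_{n+1}/u_n)&=a_Nu_n^2+E_n,\qquad E_n=O\big(N(U_n|v_n|+U_n^3+|N^3v_n|^{10})\big),\\
w_{n+1}-w_n&=1+O\big(U_n+N^3|v_n|+|w_n|U_n^3+N^{30}|v_n|^9\big).
\end{align*}
Write $U_*=U_{n_1}\leq(r/r_1)^N$. Since $e^{-\gamma N}\leq|a_N|\leq r_1^{-2N}$, the number $T$ is exponentially large, $\log T=O(N)$, and
\[
TU_*^3\leq(re^\gamma/r_1^3)^N.
\]
Put $s_n=T+n-n_1$ and $-1/(2a_Nu_n^2)=s_ne^{\ell_n}$, with $\ell_{n_1}=0$. Then
\[
\ell_{n+1}=\ell_n+\frac{e^{-\ell_n}-1}{s_n}+O(s_n^{-2})-2E_n.
\]
As long as $|\ell_n|\leq1/10$ and $|w_n-n|\leq n/5$, we have $U_n\leq2U_*(T/s_n)^{1/2}$. Therefore $w_{n+1}-w_n=1+o(1)$ as $N\to\infty$, uniformly in $n$, and
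\[
\sum|E_n|=O\big(NU_*\log T+NTU_*^3+N^{-5}\big)=o(1).
\]
The term $(e^{-\ell_n}-1)/s_n$ does not increase $|\ell_n|$. So both inequalities persist for all $n$.

Thus $|X_n|\leq(1+o(1))|X_{n_1}|$, which gives \eqref{eq:control}. For fixed $N$ and $n\to\infty$ we have $E_n=O(n^{-3/2})$, so the increments of $w_n$ and of $-1/(2a_Nu_n^2)$ tend to $1$. Hence $nv_n\to1$ and $\sqrt n\,u_n\to u_{n_1}\sqrt T$. A special change of coordinates only multiplies these limits by constants, and the result follows.
\end{proof}

\subsection{Transition to a Siegel disc on the other axis}
Now $g$ and $N$ are fixed. The next statement completes the proof of Proposition~\ref{propos:step}, after halving $\varepsilon$.

\begin{propos}\label{propos:trap}
For $p'$ equal to one of $p_\pm$, there is $f'\in\mathcal C$, $\varepsilon$-close to $g$, such that $(f',p')$ is of type $X$, $m(f',p')<\varepsilon$, and $|f'^n(p')|\leq|g^n(p')|+\varepsilon$ for all $n$.
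\end{propos}
\begin{proof}
One of the numbers $\im(De^{i\pi/4})$ and $\im(\overline De^{i\pi/4})$ has modulus at least $|D|/\sqrt2$. We choose $p'$ and the sign of $u$ so that this number is positive and $\sqrt n\,u_n\to1$. We assume that it is the first number. In the other case one replaces $\eta$ below by $-\eta$ and takes the complex conjugates of the equations.

Let $\Phi(s)=\int_0^se^{i\sigma}\sigma^{-1/2}d\sigma$. Rotating the contour of the tail gives $|\Phi(s)-\sqrt\pi e^{i\pi/4}|\leq s^{-1/2}$. Hence
\begin{equation}\label{eq:fresnel}
\im\big(D\Phi(s)\big)\geq\tfrac23|D|\qquad\text{for }s\geq\pi.
\end{equation}
Let $\eta=2\pi q\,3^{-m}\theta_3$ with $m\to\infty$, let $c=\eta^{3/4}$, and put
\[
f'=\big(g_1+\kappa c\,x^{N+1},\ e^{i\eta/q}g_2\big).
\]
The constant $\kappa$ is chosen so that the new term adds $-cu^2$ to $\dot u$. The $x$-axis is now parabolic of order $N$, and the frequency of $\mu'=\mu e^{i\eta/q}$ is $3$-admissible.

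We shall choose a large integer $L$ depending only on $N$ and $q$, then $M$ large with respect to $L$, then a large time $T_0$. Finally we let $\eta\to0$.

\emph{The equations.} The normalization \eqref{eq:double}, carried to order $M$, extends holomorphically to $f'$, with $\eta$ and $c$ as independent small parameters. We keep the monomials that are resonant for $g$. One step of $f'$ is then the time-one map of a polynomial field in $(u,v)$, up to factors $1+O(\rho^M)$, where $\rho=|u|^{1/N}+|v|^{1/q}$. Spreading these factors over unit time intervals, we interpolate the orbit by a path along which $z=1/u$ and $w=1/v$ satisfy
\begin{align}
\dot z&=c+\frac1{2z}+O\big(c|u|+|u|^2+|v|+|z|\rho^M\big),\label{eq:z}\\
\dot w&=-i\eta w+B(v)+Du+O\big(|u|(c+|u|+|v|)+|w|\rho^M\big).\label{eq:w}
\end{align}
Here $B$ is a polynomial with bounded coefficients, and $B(0)=1+O(c)$.

Let $z_0$ be the positive solution of $\dot z_0=c+1/(2z_0)$ with $z_0(0)=0$. Then
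\[
\max\{\sqrt t,ct\}\leq z_0(t)\leq\sqrt t+ct.
\]
The difference $z-z_0$ has derivative $-(z-z_0)/(2zz_0)$ plus the error in \eqref{eq:z}. So, as long as
\begin{equation}\label{eq:hyp}
|z-z_0|\leq z_0/10,
\end{equation}
$|z-z_0|$ grows at most by the integral of that error. Under \eqref{eq:hyp} we also have $\int_{T_0}^t|u|=O(c^{-1}|\log\eta|)$ for $t\leq\eta^{-L}$.

\emph{Times $T_0\leq t\leq\pi/\eta$.} We can assume $|z(T_0)-\sqrt{T_0}|\leq\sqrt{T_0}/100$ and $|w(T_0)-T_0|\leq T_0/100$. As long as \eqref{eq:hyp} holds and $t/2\leq|w|\leq2t$, the error in \eqref{eq:z} is $O(1/t+c/\sqrt t)$. Also \eqref{eq:w} gives
\[
\frac d{dt}(e^{i\eta t}w)=e^{i\eta t}(1+Du)+O(c+1/t).
\]
Since $|e^{i\eta t}-1|/\eta$ lies between $2t/\pi$ and $t$, these bounds persist up to $\pi/\eta$ when $T_0$ is large. Put
\[
W=w-\frac{B(0)}{i\eta},\qquad I(t)=\int_{T_0}^tu(s)e^{i\eta s}ds.
\]
Integrating, we get at $t=\pi/\eta$
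\begin{equation}\label{eq:first}
e^{i\eta t}W=i/\eta+DI(t)+o(\eta^{-1/2}).
\end{equation}
Moreover $\sqrt t\,u\to1$ as $\eta\to0$ with $\eta t$ fixed. By dominated convergence $I(\pi/\eta)=\eta^{-1/2}(\Phi(\pi)+o(1))$. So \eqref{eq:fresnel} shows that $W(\pi/\eta)$ is in the interior of
\[
\Omega=\{|W|\geq\eta^{-1}+\tfrac18|D|\eta^{-1/2}\}.
\]

\emph{Times $\pi/\eta\leq t\leq\eta^{-L}$.} On $\Omega$ we have $|w|\geq(|W|-\eta^{-1})/2$, so $v=O(\eta^{1/2})$. When $u=0$ the polynomial field is $\dot W=-i\eta W+B(v)-B(0)$. It becomes $\dot\zeta=-i\eta\zeta$ in the variable $\zeta=We^{\chi(W)}$, where
\[
\chi(\infty)=0,\qquad\chi'(W)=\frac{-i\eta}{-i\eta W+B(v)-B(0)}-\frac1W=O\Big(\frac{|v|}{\eta|W|^2}\Big).
\]
There is no residue at infinity, so $\chi$ is single valued. Integration along rays gives $\chi=O(\eta|\log\eta|)$. Hence $d\zeta/dW=1+O(c+|v|)$, and $\zeta$ is univalent on $\Omega$.

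Assume that up to time $t$ we have \eqref{eq:hyp}, $W\in\Omega$ and $|W|\leq2/\eta$. Then $\rho^M=O(\eta^{3L})$ by the choice of $M$, and the terms containing it are negligible. The argument of $W$ turns at speed $\eta(1+o(1))$. If $\vartheta$ is the angle between $W$ and $-B(0)/(i\eta)$, then $|w|\geq\mathrm{const}\cdot(\eta^{-1/2}+\vartheta/\eta)$. Therefore
\begin{equation}\label{eq:mean}
\int_J|v|=O(|\log\eta|)\quad\text{on every time interval $J$ of length at most }1/\eta.
\end{equation}
Since $\eta|\log\eta|=o(c)$, equation \eqref{eq:z} now gives $z=z_0(1+o(1))$.

Next, \eqref{eq:w} gives $\dot\zeta=-i\eta\zeta+Du+O(|u|(c+|u|+|v|)+\eta^{2L})$. By \eqref{eq:mean} and the bound on $\int|u|$, the integral of the error is $O(|\log\eta|^2)$. Also $\zeta=W+O(|\log\eta|)$. So \eqref{eq:first} holds at time $t$, with $\zeta$ in place of $W$.

We claim that $I(t)=\eta^{-1/2}(\Phi(\eta t)+o(1))$, uniformly in $t$. For $t\leq A/\eta$, with $A$ fixed, this is again dominated convergence. For later times we use $\dot u=O(t^{-3/2}+|v|/t)$, which follows from \eqref{eq:z}. By \eqref{eq:mean}, an integration by parts bounds the rest of the integral by
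\[
\eta^{-1}\Big(2\sup_{s\geq A/\eta}|u|+\int_{A/\eta}^t|\dot u|\Big)=\eta^{-1/2}\big(O(A^{-1/2})+o(1)\big).
\]
Letting $A\to\infty$ proves the claim. It follows that
\begin{equation}\label{eq:trapped}
|\zeta(t)|=\eta^{-1}+\eta^{-1/2}\big(\im(D\Phi(\eta t))+o(1)\big)\geq\eta^{-1}+\tfrac12|D|\eta^{-1/2}.
\end{equation}
So all our assumptions hold with room to spare, and they persist up to $\eta^{-L}$.

\emph{Times $t\geq\eta^{-L}$.} In this part $K$ denotes exponents which depend only on $N$ and $q$, and not on $L$ or $M$. Define a coordinate $\widehat Y$, equal to $Y$ times a non vanishing function of $v$, by
\[
\widehat Y^q=\big(\eta^{-1}+\tfrac14|D|\eta^{-1/2}\big)/\zeta.
\]
Its range contains the closed unit disc. There the derivatives of this change of coordinate and of its inverse are at most $\eta^{-K}$. By \eqref{eq:trapped}, at time $n_2=\lfloor\eta^{-L}\rfloor$ we have $|\widehat Y|\leq1-\mathrm{const}\cdot\eta^{1/2}$.

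On the axis $X=0$, the map $f'$ is the rotation by $\mu'$ up to $O(\eta^{3L-K})$. By \eqref{eq:dioph}, the small divisor hypotheses of Theorem~\ref{teor:siegel} and Lemma~\ref{lemma:disc} hold with $\delta=\eta^2$. For large $L$, Theorem~\ref{teor:siegel} therefore linearizes $f'$ on this axis. After shrinking the disc by $O(\delta)$ and restricting to $|X|<\eta^K$, we can rescale and apply Lemma~\ref{lemma:disc}, to order $2N$. We obtain coordinates in which
\[
z_{n+1}=z_n+c+O(\eta^{-K}|u_n|),\qquad\widehat Y_{n+1}=\mu'\widehat Y_n\big(1+O(\eta^{-K}|u_n|^2)\big).
\]
At time $n_2$ we have $z=(1+o(1))\eta^{3/4-L}$. So for large $L$ the orbit is in the domain of these coordinates, and passing to them multiplies $z$ by $1+o(1)$ and $\widehat Y$ by $1+o(\eta)$. By induction $\re z_{n+1}\geq\re z_n+c/2$, and the total change of $\log(\mu'^{-n}\widehat Y_n)$ is $O(\eta^{L-K-2})=o(\eta)$. Thus the orbit never leaves the domain, $0\neq x_n\to0$, and $|\widehat Y_n|$ has a positive limit inside the Siegel disc. So $(f',p')$ is of type $X$.

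Finally, for $n\geq T_0$ we have found $u_n=O(n^{-1/2})$ and $v_n=O(1/n+\eta^{1/2})$. For $n\leq T_0$ the orbit tends to that of $g$ as $\eta\to0$. This gives the remaining assertions.
\end{proof}

\subsection{Proof of the Theorem}
Choose a $2$-admissible number and a fraction whose exact denominator $q$ is a power of $3$, forming a pair in the given open set. Let $\lambda,\mu$ be the corresponding multipliers. For small $\kappa>0$, put $f_0=(\lambda x,\mu y(1-\kappa y^q))$ and $p_0=(1/4,1/4)$. This pair is of type $Y$.

Applying Proposition~\ref{propos:step} repeatedly, with rapidly decreasing numbers $\varepsilon_k$, we get pairs $(f_k,p_k)$ of alternating types. They converge to a special map $f$, injective on the unit bidisc, and a point $p\neq0$. We have $m(f_k,p_k)<\varepsilon_k$ for $k\geq1$, and \eqref{eq:control} keeps all the orbits in a compact subset of the bidisc. Iterating \eqref{eq:control} and passing to the limit,
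\[
|f^n(p)|\leq\max\{|f_k^n(p_k)|,\,\varepsilon_k\}+2\sum_{j>k}\varepsilon_j\qquad(k\geq1).
\]
Hence $\limsup_n|f^n(p)|\leq2\sum_{j\geq k}\varepsilon_j$ for every $k\geq 1$, that is, $f^n(p)\to0$.

For a pair of type $Y$ the frequencies satisfy $i\alpha+j\beta\notin\Z$ whenever $i\neq0$, and $|y_n/x_n|\to0$. The symmetric statements hold in type $X$. Each condition $i\alpha+j\beta\notin\Z$ is open, and so is the smallness of $|y_n/x_n|$ at a given time. At stage $k$ we impose those with $|i|,|j|\leq k$ that hold, together with a ratio smaller than $1/k$ at one time $n>k$. We then take the later $\varepsilon_j$ small enough to preserve them in the limit. So $1,\alpha,\beta$ are independent over $\Q$, and the directions of the orbit accumulate on both axes. This proves Theorem~\ref{teor:main}.\qed

\section{Applications}
In dimension one, the theorems of Leau--Fatou and P\'erez-Marco show that the formal class of a germ decides whether it has a convergent orbit. This fails in every other dimension.

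\begin{corol}
For every $d\geq2$ there is a germ of $(\C^d,0)$ which is formally conjugate to a linear isometry, and which has a convergent orbit asymptotic to no formal curve.
\end{corol}
\begin{proof}
Take the product of the germ of Theorem~\ref{teor:main} with rotations, keeping the eigenvalues multiplicatively independent. There are no resonances, so the germ is formally linearizable. The orbit has no tangent direction.
\end{proof}

The same exchange of roles applies to vector fields. With four variables every step can be integrated explicitly.

\begin{proof}[Proof of Theorem~\ref{teor:flow}]
Indices of coordinates are taken modulo $4$. Let $\Lambda_\omega=\sum i\omega_jz_j\partial_j$, where the $\omega_j$ have alternating signs. At stage $j$ we have:
\begin{itemize}
\item a monomial $u=z_j^az_{j+1}^b$, with $a,b>0$ and $a\omega_j+b\omega_{j+1}=0$;
\item a point $p$ with nonzero coordinates, and a number $\kappa>0$;
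\item an automorphism $H_j$ of $\C^4$ tangent to the identity at $0$.
\end{itemize}
The vector field of this stage is the image under $H_j$ of
\[
Z=\Lambda_\omega+c(u)z_{j-1}\partial_{j-1},\qquad c(u)=i\kappa\big(e^{i\pi u/(2u(p))}-1\big).
\]
We have $\re c<0$ on the segment $(0,u(p)]$. Along the trajectory of $p$, the coordinate $z_{j-1}$ tends to zero and the other moduli are constant. Let $\Pi_j$ be the closed polydisc in $\{z_{j-1}=0\}$ with radii $|p_i|$, $i\neq j-1$. We start from any such data with $H_1=\mathrm{id}$.

To pass to stage $j+1$, first change $\omega_{j+2}$ slightly, so that some monomial $u'=z_{j+1}^{a'}z_{j+2}^{b'}$ is resonant. Then add a small $\kappa'>0$ to $\omega_j$, and define $c'$ from $\kappa'$ and $u'(p)$ as above. With the new frequencies $\omega'$ put
\[
Z'=\Lambda_{\omega'}+c(u)z_{j-1}\partial_{j-1}+c'(u')z_j\partial_j.
\]
On any given compact set $Z'$ is as close to $Z$ as we wish. We have $Z'(u')=0$ and $Z'(u)=\Theta u$, where $\Theta=ia\kappa'e^{i\pi u'/(2u'(p))}$ has no zeros. Let $G_j$ be the automorphism which multiplies $z_{j-1}$ by
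\[
\exp\Big(\Theta^{-1}\int_0^uc(s)\frac{ds}s\Big).
\]
It carries $\Lambda_{\omega'}+c'(u')z_j\partial_j$ to $Z'$. So we are at stage $j+1$, with $H_{j+1}=H_j\circ G_j$ and the point $G_j^{-1}(p)$. Only the coordinate $p_{j-1}$ has changed, and it tends to zero with $\kappa'$.

Along the $Z'$-trajectory of $p$ we have $u=u(p)e^{-a\kappa't}$, so no modulus increases. Hence the new trajectory is as close as we wish to the old one up to a given large time, and afterwards stays as close as we wish to $H_j(\Pi_j)$. Its initial point does not change.

The factor defining $G_j$ equals $1$ on $\{z_j=0\}$, which contains $\Pi_{j+1}$. At the following step the coordinate $p_j$ becomes as small as we wish. We make it smaller than $2^{-j}$, and so small that this factor has modulus at most $1+2^{-j}$ on the polydisc whose radii are four times the new $|p_i|$. The numbers $|p_i|$ never increase, so $H_j(\Pi_j)\subset4\Pi_j$, and these sets shrink to $0$.

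If the successive perturbations are small enough on larger and larger balls, the fields converge to an entire vector field. As in the proof of Theorem~\ref{teor:main}, its trajectory through the common initial point tends to $0$. At stage $j$ the frequency $\omega_{j-1}$ can be changed freely. So every integer relation among $2\pi,\omega_1,\dots,\omega_4$ can be broken at some stage, and kept broken afterwards.

The trajectory extends to a solution $\varphi$ on a half-strip $S=\{\re t>t_0,\ |\im t|<\delta\}$, with $\varphi\to0$ at infinity. We check that $\varphi$ is injective for small $\delta$. Otherwise it has a period $T\neq0$ with $|\im T|<2\delta$. A Lipschitz field has no arbitrarily short periods, so $T$ is not purely imaginary. It is not real, because $\varphi\to0$. Then $S$ covers a neighborhood of one end of $\C/T\Z$, and $\varphi$ is a holomorphic function of $e^{\pm2\pi it/T}$ vanishing at $0$. Its leading term shows that a nonzero integer multiple of $2\pi i/T$ is an eigenvalue. This is impossible, as the eigenvalues are purely imaginary. So $\varphi$, in the parameter $1/t$, is a parabolic curve of the time-one map.
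\end{proof}

\begin{thebibliography}{99}
\bibitem{AB}M. Abate, \emph{The residual index and the dynamics of holomorphic maps tangent to the identity}, Duke Math. J. 107 (2001), 173--207.
\bibitem{AK}D. V. Anosov and A. B. Katok, \emph{New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc. 23 (1970), 1--35.
\bibitem{ABDPR}M. Astorg, X. Buff, R. Dujardin, H. Peters and J. Raissy, \emph{A two-dimensional polynomial mapping with a wandering Fatou component}, Ann. of Math. 184 (2016), 263--313.
\bibitem{BR}F. Bracci, \emph{The dynamics of holomorphic maps near curves of fixed points}, Ann. Sc. Norm. Super. Pisa (5) 2 (2003), 493--520.
\bibitem{BZ}F. Bracci and D. Zaitsev, \emph{Dynamics of one-resonant biholomorphisms}, J. Eur. Math. Soc. 15 (2013), 179--200.
\bibitem{CS}C. Camacho and P. Sad, \emph{Invariant varieties through singularities of holomorphic vector fields}, Ann. of Math. 115 (1982), 579--595.
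\bibitem{CG}L. Carleson and T. W. Gamelin, \emph{Complex dynamics}, Springer, 1993.
\bibitem{DI}F. Degli Innocenti, \emph{Holomorphic dynamics near germs of singular curves}, arXiv:math/0502044.
\bibitem{FMS}B. Fayad, J.-P. Marco and D. Sauzin, \emph{Attracted by an elliptic fixed point}, Ast\'erisque 416 (2020).
\bibitem{HA}M. Hakim, \emph{Analytic transformations of $(\C^p,0)$ tangent to the identity}, Duke Math. J. 92 (1998), 403--428.
\bibitem{HE}M. R. Herman, \emph{Are there critical points on the boundaries of singular domains?}, Comm. Math. Phys. 99 (1985), 593--612.
\bibitem{LH}L. L\'opez-Hernanz, \emph{Local dynamics of tangent to the identity biholomorphisms in dimension two}, arXiv:2610.01520.
\bibitem{LRSV}L. L\'opez-Hernanz, J. Rib\'on, F. Sanz S\'anchez and L. Vivas, \emph{Stable manifolds of biholomorphisms in $\C^n$ asymptotic to formal curves}, arXiv:2002.07102.
\bibitem{LRT}M. Lyubich, R. Radu and R. Tanase, \emph{Hedgehogs in higher dimensions and their applications}, Ast\'erisque 416 (2020).
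\bibitem{PM1}R. P\'erez-Marco, \emph{Sur une question de Dulac et Fatou}, C. R. Acad. Sci. Paris S\'er. I 321 (1995), 1045--1048.
\bibitem{PM2}R. P\'erez-Marco, \emph{Fixed points and circle maps}, Acta Math. 179 (1997), 243--294.
\bibitem{YO}J.-C. Yoccoz, \emph{Petits diviseurs en dimension 1}, Ast\'erisque 231 (1995).
\end{thebibliography}
\end{document}
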